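\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sm}{\mathsf m}
\newcommand{\sn}{\mathsf n}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

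\title[Arithmeticity of acylindrical and cusped manifolds]{Arithmeticity and totally geodesic submanifolds of acylindrical and cusped hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a geometrically finite hyperbolic $3$-manifold with acylindrical compact core and infinitely many closed geodesic planes in the interior of its convex core covers an arithmetic orbifold. We also determine how Miller's arithmeticity theorem for manifolds with Fuchsian ends behaves in the presence of cusps. It persists for submanifolds of dimension at least three, and for surfaces when the core has compact boundary, but fails for surfaces in general. The main tool is a measure rigidity theorem valid for every discrete subgroup of $\SO_0(n,1)$.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Bader, Fisher, Miller, and Stover \cite{BFMS}, proved independently for closed $3$-manifolds by Margulis and Mohammadi \cite{MM}, a nonarithmetic finite-volume hyperbolic manifold has only finitely many maximal totally geodesic submanifolds of dimension at least two. Answering a question of Oh, Miller \cite{Miller} recently found an infinite-volume counterpart. If a convex cocompact manifold has \emph{Fuchsian ends}, meaning that its convex core has nonempty interior and totally geodesic boundary, and infinitely many maximal properly immersed such submanifolds meet the core, then it covers an arithmetic manifold.

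Miller's proof transfers the dynamics to the boundary of the core, and needs this boundary to be compact and totally geodesic. It leaves two questions. The first is what happens when the boundary is bent. In dimension three the natural class is that of acylindrical manifolds, where McMullen--Mohammadi--Oh \cite{MMO} and Benoist--Oh \cite{BO} showed that every plane is closed or dense in the interior of the core. The second is whether the theorem extends to geometrically finite manifolds with Fuchsian ends, as is expected in \cite[\S1]{Miller}. We answer both.

Throughout, $2\le m<n$ and $G=\SO_0(n,1)$. A hyperbolic manifold $Y=\Gamma\backslash\HH^n$ is always assumed to have $\Gamma<G$ Zariski dense, so that the interior $Y^*$ of its convex core is nonempty. We write $\cC$ for the space of $m$-planes in $\HH^n$, $\lambda$ for its Haar measure, and $\cC^*$ for the set of planes whose image meets $Y^*$.

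\begin{thm}\label{thm:acyl}
Let $Y$ be a geometrically finite hyperbolic $3$-manifold whose compact core is acylindrical. If $Y^*$ contains infinitely many closed geodesic planes, then $Y$ covers an arithmetic orbifold, and the suitably normalized counting measures on the corresponding $\Gamma$-orbits converge to $\lambda$ on $\cC^*$.

In all cases, an ergodic $\Gamma$-invariant Radon measure on $\cC^*$ is a multiple of $\lambda$ or of the counting measure on a closed orbit.
\end{thm}

An acylindrical manifold of infinite volume has a continuum of deformations, and \cite{Miller} concerns just one of them. Arithmetic lattices have countably many finitely generated subgroups up to conjugacy, so all but countably many deformations have only finitely many closed planes in $Y^*$.

As in \cite{Miller}, a properly immersed totally geodesic submanifold is \emph{maximal} if it lies in no other of larger dimension except $Y$.

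\begin{thm}\label{thm:fuchsian}
Let $Y$ be an infinite-volume geometrically finite hyperbolic $n$-manifold with Fuchsian ends. Suppose that infinitely many maximal properly immersed totally geodesic $m$-submanifolds meet $\core(Y)$. If $m\ge3$, or if $\partial\core(Y)$ is compact, then $Y$ covers an arithmetic orbifold.
\end{thm}

Our conclusion is that $\Gamma$ lies in an arithmetic lattice. In the convex cocompact case, the last step of \cite[\S8.6]{Miller} removes the torsion from any such lattice, so Theorem~\ref{thm:fuchsian} recovers \cite[Thm~1.1]{Miller}. In the case that we have excluded, the expected extension is false.

\begin{thm}\label{thm:counter}
There is a geometrically finite hyperbolic $3$-manifold $Y$ with Fuchsian ends which covers no arithmetic orbifold but contains infinitely many properly immersed, totally geodesic, convex cocompact pairs of pants meeting $Y^*$.
\end{thm}

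Some hypothesis must replace that of Fuchsian ends, by the examples in \cite[\S9]{Miller}. It can, however, be placed entirely on the submanifolds.

\begin{thm}\label{thm:volume}
Let $Y$ be any convex cocompact hyperbolic $n$-manifold, and let $Y_1$ be the open unit neighborhood of its core. Let $\Sigma_i$ be a sequence of properly immersed totally geodesic $m$-submanifolds meeting $Y_1$, such that no proper geodesic subspace of $\HH^n$ contains lifts of infinitely many terms. If
$$\inf_i\frac{\vol(\core(\Sigma_i))}{\vol(\Sigma_i\cap Y_1)}>0,$$
then $Y$ covers an arithmetic orbifold.
\end{thm}

The positive results rest on a measure rigidity theorem that involves no geometry of the quotient. For a geodesic subspace $F\subseteq\HH^n$, let $V_F\subseteq\R^{n,1}$ be its span, $\cV_F\subseteq\cC$ the set of planes contained in $F$, and $\lambda_F$ the Haar measure of $\cV_F$. A \emph{current} is a $\Gamma$-invariant Radon measure on an open invariant set $\cO\subseteq\cC$. A \emph{field} is a measurable assignment $C\mapsto\zeta_C\in\Prob(\PP(V_C))$. We call a current \emph{irreducible} if no invariant set of positive measure carries a $\Gamma$-equivariant field.

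\begin{thm}\label{thm:measure}
Let $\Gamma<G$ be any discrete subgroup and let $\eta$ be an irreducible current. Then there are countably many geodesic subspaces $F_j\subseteq\HH^n$ of dimension at least $m$ such that $\eta\ll\sum_j\lambda_{F_j}$.
\end{thm}

\medskip\noindent\textbf{Outline of the proofs.}
Section~\ref{sec:limits} gives a criterion for irreducibility by mass transport, in the spirit of Adams \cite{Adams}. Section~\ref{sec:ac} proves Theorem~\ref{thm:measure}. In place of a unipotent flow we use a reversible Markov chain confined to a compact set of planes. Its transition probabilities are smooth, so nearby trajectories can be coupled. This lets us run the exponential drift of Benoist--Quint \cite{BQ}, in the configuration of Eskin--Mirzakhani and Eskin--Lindenstrauss \cite{EM,EL}. As in Margulis--Tomanov \cite{MT}, the support of the stable conditional measures is compared with the invariance of the unstable ones. A theorem of De Philippis and Rindler then gives absolute continuity.

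Section~\ref{sec:BR} identifies the resulting measure class with the Burger--Roblin class. Section~\ref{sec:super} proves arithmeticity. We use the suspension construction of \cite{BFMS} and, like Miller, both the Burger--Roblin and the Bowen--Margulis--Sullivan classes. We finish differently, by a semialgebraic argument on the Zariski closure of the graph of the representation; compare Kim--Oh \cite{KO}. Section~\ref{sec:proofs} contains the geometric applications and Section~\ref{sec:example} the counterexample.

Three further devices are adapted from \cite{Miller}: the blow-up in Lemma~\ref{lem:noncon}, the averaging over scales in Lemma~\ref{lem:atomic}, and the comparison of two boundary components in Lemma~\ref{lem:proper}.

\section{Background}\label{sec:background}

\subsection{Planes and pencils}
We use the hyperboloid model, with basepoint $o$ and a Euclidean norm $\|\cdot\|$ invariant under the stabilizer of $o$. Boundary points are represented by future null vectors of norm one. For such a vector $v$, and $g\in G$ with $d=d(o,go)$,
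\begin{equation}\label{eq:norm}
\|gv\|=\cosh d-\sinh d\,\cos\angle_o(v,g^{-1}o).
\end{equation}
A subset of $\partial F$ \emph{spans} $F$ if it spans $V_F$. We write $\Gamma_F$ for the stabilizer of $F$, $\Lambda$ for the limit set of $\Gamma$, and $D=\Hull(\Lambda)$. For geodesic subspaces $E\not\subseteq F$, let $z(E,F)\in\Prob(\PP(V_E))$ be the law of the orthogonal projection to $V_E$ of a uniformly chosen unit vector of $V_F^\perp$. The map $z$ is $G$-equivariant.

For a null vector $v$ and $e\perp v$, let $u_v(e)\in G$ be the exponential of $x\mapsto\langle x,v\rangle e-\langle x,e\rangle v$. It is additive in $e$, and
$$gu_v(e)g^{-1}=u_{gv}(ge),\qquad u_{tv}(e)=u_v(te).$$
If $v\in V_C$ and $e\in V_C^\perp$, then $u_v(e)V_C=\{x+\langle x,v\rangle e\mid x\in V_C\}$. The \emph{pencil} $\{u_v(e)C\mid e\in V_C^\perp\}$ consists of the planes whose boundaries pass through $v$ with the same tangent space as $\partial C$. It is an affine space, and $G$ maps pencils to pencils by similarities.

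We will often \emph{pass to a limit field}, meaning the following. If Radon measures on a bundle with compact fibers project to a sequence converging to $\eta$, then a subsequence converges to a measure projecting to $\eta$. Its disintegration is equivariant under any bundle map that asymptotically preserves the measures.

\subsection{Results that we use}

\begin{thm}[Ledrappier \cite{Led}]\label{thm:led}
Let $B$ be a linear cocycle, bounded with bounded inverse, over a probability-preserving map $T$ which need not be invertible. Suppose that all its Lyapunov exponents vanish. Then every invariant lift of the measure to the projective bundle has conditional measures satisfying $\zeta_{T\omega}=B(\omega)_*\zeta_\omega$.
\end{thm}

\begin{thm}[Alberti--Marchese \cite{AM}, De Philippis--Rindler \cite{DPR}]\label{thm:dpr}
Every finite measure $\mu$ on a manifold $X$ has a measurable family of subspaces $V(\mu,x)\subseteq T_xX$ with the following properties. If $\mu=\int\mu_t\,dt$, where $\mu_t$ is absolutely continuous on a submanifold $E_t$, then $T_xE_t\subseteq V(\mu,x)$ for almost every $t$ and $\mu_t$-almost every $x$. If $V(\mu,x)=T_xX$ for $\mu$-almost every $x$, then $\mu$ is absolutely continuous.
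\end{thm}

We also use the \emph{projection theorem} \cite[Thm~9.7]{Mat}. If a compactly supported measure $\sigma$ on Euclidean space has finite energy $I_q(\sigma)=\iint|x-y|^{-q}d\sigma\,d\sigma$, then almost all its orthogonal projections to $q$-planes are absolutely continuous, and the mean of their squared $L^2$-norms is $O(I_q(\sigma))$.

Let $MAN$ be a minimal parabolic subgroup, with $M\cong\SO(n-1)$ and $N\cong\R^{n-1}$. Let $g^\pm$ be the endpoints of the frame $g$, with $g^+$ invariant under right translation by $N$. Fix a plane $C_*$ containing the axis of $A$, and let $U\cong\R^{m-1}$ be its stabilizer in $N$.

Suppose that $\Gamma$ is geometrically finite and Zariski dense, with critical exponent $\delta$. By Sullivan \cite{Sul}, $\dim\Lambda=\delta$, the Patterson--Sullivan measure $\nu$ has pointwise dimension $\delta$ almost everywhere, and the BMS measure is finite. In the BMS class on $G$ both $g^+$ and $g^-$ are distributed by $\nu$. In the BR class only $g^+$ is. All other coordinates are smooth.

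\begin{thm}[Winter \cite{Win}, Maucourant--Schapira \cite{MS}]\label{thm:erg}
For such $\Gamma$, the group $A$ is ergodic on $\Gamma\backslash G$ for the BMS class. If $\delta>n-m$, then $U$ is ergodic for the BR class.
\end{thm}

\begin{thm}[Zimmer \cite{Zim}, Bader--Duchesne--L\'ecureux \cite{BDL}]\label{thm:bdl}
Let $H=\mathbf H(k)$ be a linear algebraic group over a local field of characteristic zero, acting algebraically on $X=\mathbf X(k)$. The orbit spaces of $H$ on $X$ and on $\Prob(X)$ are countably separated. For $\zeta\in\Prob(X)$, the stabilizer of $\zeta$ is a compact extension of the normal algebraic subgroup fixing the support of $\zeta$ pointwise. For archimedean $k$ this stabilizer is real algebraic.
\end{thm}

\section{Limiting currents and irreducibility}\label{sec:limits}

An orbit that is closed in $\cO$ is discrete, so its counting measure is a current. A \emph{limiting current} of closed orbits $\Gamma C_i$ is a weak-$*$ limit on $\cO$ of multiples $\eta_i$ of their counting measures.

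\begin{lemma}\label{lem:noncon}
Let $\eta_0$ be the restriction of a limiting current to an invariant set, and suppose that $\eta_0$ is irreducible. If $\eta_0(\cV_F)>0$ and $F\ne\HH^n$, then $F$ contains members of $\Gamma C_i$ for infinitely many $i$.
\end{lemma}

\begin{proof}
Shrink $F$ until it is minimal with $\eta_0(\cV_F)>0$. Distinct translates of $\cV_F$ then meet in null sets. If the conclusion fails, then for large $i$ the $\Gamma_F$-equivariant field $z(C,F)$ is defined $\eta_i$-almost everywhere. Pass to a limit field, restrict it to $\cV_F$, and transport it to the translates of $\cV_F$. This contradicts irreducibility.
\end{proof}

Let $\cK$ be a Borel set with compact closure in $\cO$. A \emph{return} of a plane $C$ is an orbit point $\gamma o$ with $\gamma^{-1}C\in\cK$. Returns stay a bounded distance from $C$. Let $\Lambda_C\subseteq\partial C$ be their accumulation set. For a current $\eta$ and a measurable $\Gamma$-invariant relation $\mathcal R(C,x,y)$, the substitution $C\mapsto\gamma^{-1}C$ gives the mass transport identity
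\begin{equation}\label{eq:mtp}
\int_\cK\#\{\text{returns }y\mid\mathcal R(C,o,y)\}\,d\eta=\int_\cK\#\{\text{returns }x\mid\mathcal R(C,x,o)\}\,d\eta.
\end{equation}

\begin{lemma}\label{lem:end}
Suppose that the current $\eta$ carries an equivariant field and that $\Lambda_C$ spans $C$ for almost every $C\in\cK$. Then there is an equivariant measurable choice of $\xi_C\in\partial C$ on $\Gamma\cK$. If $N_{R,t}(C)$ counts the returns $y$ with $d(o,y)\le t$ and $d(o,[y,\xi_C))\le R$, then $\int_\cK N_{R,t}\,d\eta=O_R(t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
For $p\in C$ put
$$\Phi_C(p)=\int\log\frac{\langle x,x\rangle+2\langle x,p\rangle^2}{\|x\|^2}\,d\zeta_C([x]).$$
This is equivariant up to an additive constant. Along a geodesic the integrand has the form $\log(ae^{2t}+b+ce^{-2t})$ with $a,b,c\ge0$. It is therefore strictly convex or affine, and for no $x$ is it affine along every geodesic. If $\Phi_C$ attains its minimum, it thus does so on a proper geodesic subspace $B_C\subset C$, possibly a point. Otherwise the closures of its nonempty sublevel sets meet in a single point $\xi_C\in\partial C$.

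In the first case, let $\mathcal R(C,x,y)$ say that the nearest-point projection of $y$ to $B_C$ is within $R$ of $x$. The right integrand in \eqref{eq:mtp} is bounded, so the left is finite almost everywhere for every $R$. Hence $\Lambda_C\subseteq\partial B_C$, and this case has measure zero.

The estimate also follows from \eqref{eq:mtp}, since the $R$-neighborhood of a segment of length $t+R$ contains $O_R(t)$ orbit points.
\end{proof}

We call $\cO$ \emph{branching} if $\cO=\Gamma\cK$ for a nonempty open $\cK$ with compact closure in $\cO$, and there is $\eps>0$ such that for every $C\in\overline\cK$ some $v_0,\dots,v_m\in\Lambda_C$ satisfy $\|v_0\wedge\dots\wedge v_m\|\ge\eps$.

\begin{prop}\label{prop:branch}
Every current on a branching set is irreducible.
\end{prop}

\begin{proof}
There is $\theta>0$ such that, for every $L$, each $C\in\overline\cK$ has three returns farther than $L$ from $o$ which make pairwise angles greater than $2\theta$ at $o$. Being a return is an open condition on $C$, so by compactness these may be chosen within some distance $L'$ of $o$. At least two of the three make an angle greater than $\theta$ with any prescribed direction.

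Suppose that a nonzero current carries an equivariant field, and take $\xi_C$ from Lemma~\ref{lem:end}. Starting with the ray from $\xi_C$ to $o$, apply the preceding observation repeatedly. We obtain a binary tree of returns with edge lengths in $[L,L']$ and all angles at least $\theta$. For large $L$, the tree together with the ray is uniformly quasi-isometrically embedded and has distinct vertices. So for some $R$ we have $N_{R,kL'}\ge2^k$ on $\cK$ for all $k$, contradicting Lemma~\ref{lem:end}.
\end{proof}

\section{Absolute continuity of irreducible currents}\label{sec:ac}

In this section $\Gamma$ is any discrete subgroup and $\eta$ is a nonzero irreducible current.

\subsection{A reversible Markov chain}
Let $S\subset\Gamma$ be a finite symmetric set containing $1$, and let $f:\cC\to[0,1]$ be smooth with compact support in $\cO$. Put
$$p_s(C)=f(C)f(sC)/|S|\quad(s\ne1),\qquad p_1=1-\textstyle\sum_{s\ne1}p_s.$$
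Since $p_s(C)=p_{s^{-1}}(sC)$, the chain that moves from $C$ to $sC$ with probability $p_s(C)$ is reversible for $\eta$. A set or field is \emph{chain-invariant} if it is equivariant under the moves of positive probability.

Let $S$ and $\{f>0\}$ exhaust $\Gamma$ and $\cO$. If at every stage $\{f>0\}$ carried a chain-invariant field, a limit field would contradict irreducibility. So we can fix $S$, $f$, and a chain-invariant $\cA\subseteq\{f>0\}$ of positive measure such that
\begin{equation}\label{eq:nofield}
\text{no chain-invariant subset of $\cA$ of positive measure carries a chain-invariant field.}
\end{equation}
We may always shrink $\cA$ to a chain-invariant subset of positive measure, and we normalize $\eta(\cA)=1$.

Let $\mathbf P$ be the law of the stationary two-sided trajectory $\omega=(C,(s_j)_{j\in\mathbb Z})$ in $\cA$. Here $g_0=1$, $g_j=s_jg_{j-1}$, and the position at time $j$ is $C_j=g_jC$. Given $C$, the future $(s_1,s_2,\dots)$ and the reversed past $(s_0^{-1},s_{-1}^{-1},\dots)$ are independent runs of the chain. Let $T$ be the shift. Its invariant events correspond to the chain-invariant subsets of $\cA$.

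The speed $\chi=\lim d(o,g_jo)/j$ is almost surely positive. Indeed, by averaging there is a field with $\zeta_C=\sum_sp_s(C)s^{-1}_*\zeta_{sC}$. It defines an invariant lift for the cocycle $s_1:V_C\to V_{C_1}$ over the one-sided shift. Where $\chi=0$, Theorem~\ref{thm:led} makes the field chain-invariant, contrary to \eqref{eq:nofield}. Shrink $\cA$ so that $\chi\ge\chi_0>0$.

By the multiplicative ergodic theorem \cite{KM}, $g_j^{-1}o$ follows a geodesic ray with sublinear error as $j\to\pm\infty$. Let $v^\pm(\omega)\in\partial C$ be the endpoints. Then $\|g_{\pm j}v^\pm\|=e^{-\chi j+o(j)}$ as $j\to\infty$. Given $C$, the points $v^+$ and $v^-$ are independent with a common law $\mu_C$.

\begin{lemma}\label{lem:harmonic}
For almost every $C\in\cA$, the measure $\mu_C$ is non-atomic and its support spans $C$. Moreover, there is a probability $\sigma_C$ on $\partial C\cap\Lambda$, depending measurably on $C$, with $\sigma_C(B(\xi,r))\le cr^\alpha$ for all $\xi$ and $r$, where $c,\alpha>0$ depend on $C$.
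\end{lemma}

\begin{proof}
We have $\mu_C=\sum_sp_s(C)s^{-1}_*\mu_{sC}$. The largest mass of an atom is thus subharmonic, hence chain-invariant. Where it is positive, the uniform measure on the largest atoms is a chain-invariant field. So $\mu_C$ is non-atomic.

By reversibility, the density of $s^{-1}_*\mu_{sC}$ with respect to $\mu_C$ lies between $p_s(C)$ and $1/p_s(C)$. The geodesic subspace $B_C$ spanned by the support is therefore chain-invariant. It equals $C$, since otherwise $z(C,B_C)$ contradicts \eqref{eq:nofield}.

The functions $\varphi_k=\log\bigl(d(g_k^{-1})_*\mu_{C_k}/d\mu_C\bigr)(v^+)$ are the Birkhoff sums of the integrable function $\varphi_1$. Its conditional mean given $(C,s_1)$ is a relative entropy, and by \eqref{eq:nofield} this cannot vanish on an invariant set of positive measure. Thus $\varphi_k/k\to h>0$, where $h$ and $\chi$ depend only on $C$.

Fix $C$ and put $\eps=h/4n$. Condition on the event that, for all $k\ge k_0$, we have $\varphi_k\ge hk/2$ and $g_k^{-1}o$ is within $\eps k$ of the point at distance $\chi k$ on $[o,v^+)$. This has positive probability for large $k_0$. Let $\sigma_C$ be the conditional law of $v^+$. Confining $v^+$ to a ball of radius $e^{-\chi k}$ leaves $O(e^{n\eps k})$ possibilities for $g_k$. For each of them, the set where $\varphi_k\ge hk/2$ has $\mu_C$-measure at most $e^{-hk/2}$. The ball therefore has $\sigma_C$-measure $O(e^{-hk/4})$.
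\end{proof}

In particular $v^-\ne v^+$ almost surely, so $\|g_jv^-\|\to\infty$ as $j\to\infty$.

\subsection{Conditional measures on pencils}
Let $\Pi^\pm$ be the pencil of $C$ at $v^\pm$. Let $\cP^-$ be the $\sigma$-algebra generated by $\Pi^-$ and $(s_j)_{j\le0}$, and $\cP^+$ the one generated by $\Pi^+$ and $(s_j)_{j\ge1}$. Trajectories in one atom of $\cP^\pm$ are asymptotic as $j\to\pm\infty$. By the Hopf argument, invariant events are $\cP^\pm$-measurable modulo null sets. Thus shrinking $\cA$ does not change the conditional measures below.

Let $\beta_\omega$ be the law of $C$ given $\cP^-$, a probability on $\Pi^-$. Bayes' rule gives $\beta_{T\omega}\propto(s_1)_*(p_{s_1}\beta_\omega)$. To remove the weight, define
$$\Delta_\omega(C')=\prod_{j\le0}\frac{p_{s_j}(g_{j-1}C')}{p_{s_j}(g_{j-1}C)},\qquad C'\in\Pi^-.$$
Numerator and denominator differ by an exponentially small amount. The denominators decay subexponentially, because $\log p_{s_1}(C)$ is integrable. So the product converges locally uniformly, and for each $C'$ only finitely many factors vanish. None vanishes for $\beta_\omega$-almost every $C'$.

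Consider the measure $\beta_{T^{-k}\omega}/\Delta_{T^{-k}\omega}$ on the open set $\{\Delta_{T^{-k}\omega}>0\}$, and push it to $\Pi^-$ by $g_{-k}^{-1}$. As $k$ grows, these sets increase to $\Pi^-$, and by Bayes' rule the measures agree up to scalars. They define a Radon measure $\kappa_\omega$ on $\Pi^-$ with
$$\beta_\omega\propto\Delta_\omega\kappa_\omega,\qquad\kappa_{T\omega}\propto(s_1)_*\kappa_\omega.$$
Moving $C$ within an atom multiplies $\Delta$ by a constant, so $\kappa_\omega$ is $\cP^-$-measurable up to a scalar. Let $\bar\kappa_\omega$ be its pullback to $V_C^\perp$ under $e\mapsto u_{v^-}(e)C$. Its support contains $0$, and
\begin{equation}\label{eq:equiv}
\bar\kappa_{T^j\omega}\propto\bigl(\|g_jv^-\|\,g_j\bigr)_*\bar\kappa_\omega.
\end{equation}
Let $L^-(\omega)\subseteq V_C^\perp$ be the span of this support. Let $J(\omega)\subseteq L^-(\omega)$ be the closed group of translations preserving $\bar\kappa_\omega$ up to a scalar. Define $\beta^+_\omega$ and $L^+(\omega)$ by reversing time.

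\begin{lemma}\label{lem:affine}
Almost surely $J$ is a linear subspace, and $\beta_\omega$ gives zero mass to every proper affine subspace of $u_{v^-}(L^-)C$. The corresponding statement holds for $\beta^+_\omega$.
\end{lemma}

\begin{proof}
If $J/J^\circ$ is nontrivial, then $T^j$ multiplies the length of its shortest nonzero vector by $\|g_jv^-\|\to\infty$. This contradicts stationarity.

Let $E(\omega)$ be the smallest linear subspace such that $\phi_r(\omega)=\bar\kappa_\omega(B(0,r)\smallsetminus E)/\bar\kappa_\omega(B(0,r))$ tends to zero with $r$. By \eqref{eq:equiv}, $\phi_r(T^j\omega)\to0$ for each fixed $r$. Stationarity gives $\phi_r=0$, so $E=L^-$. If $\beta_\omega$ charged a proper affine subspace, the density theorem would give $E\ne L^-$ whenever $C$ is a typical point of that subspace. This event would have positive conditional probability.
\end{proof}

\subsection{Translation invariance of the conditional measures}

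\begin{prop}\label{prop:drift}
Almost surely $L^+=J=L^-$.
\end{prop}

\begin{proof}
By time reversal, $\dim L^+$ and $\dim L^-$ have the same law. It therefore suffices to show that $L^+\subseteq J$. Otherwise we may shrink $\cA$ so that $L^+\not\subseteq J$ almost surely.

\emph{Exit times.} Let $t_R$ and $\ell_R$ be the least $j\ge0$ with $d(o,g_jo)\ge R$ and $d(o,g_{-j}o)\ge R$, respectively. Choose $R$ uniformly in $[r,2r]$, independently of $\omega$. All limits are taken as $r\to\infty$, and we call a positive random variable \emph{tight} if its logarithm is bounded in probability.

With probability tending to one, $t_{2r}\le3r/\chi_0$. Each value of $t_R$ is taken on an interval of length at most $d_S=\max_{s\in S}d(o,so)$. Hence, for every fixed $R_0\ge0$ and every event $B$,
\begin{equation}\label{eq:exit}
\limsup\Pr\bigl(T^{t_{R-R_0}}\omega\in B\bigr)\le(3d_S/\chi_0)\,\mathbf P(B).
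\end{equation}
The same holds for $T^{-\ell_R}\omega$. Integrating term by term in $R$ also gives
\begin{equation}\label{eq:sum}
\limsup\Pr\Bigl(\sum_{0\le j<t_{R-R_0}}e^{d(o,g_jo)}>Ke^{R-R_0}\Bigr)\le\frac3{\chi_0K}.
\end{equation}

\emph{A nearby trajectory.} The time $\ell=\ell_R$ is a stopping time for the increasing $\sigma$-algebras $\mathcal G_k$ generated by $\Pi^+$ and $(s_j)_{j>-k}$. Given $R$, let $\omega'$ be a conditionally independent copy of $\omega$ over $\mathcal G_\ell$. It has law $\mathbf P$ and shares the symbols $(s_j)_{j>-\ell}$ with $\omega$. Given $\omega$ and $R$, its position at time $-\ell$ has law $\beta^+_{T^{-\ell}\omega}$. Moving forward to time zero, we get
$$C'=u_w(e)C,\qquad w=v^+/\|g_{-\ell}v^+\|,$$
where $e\in V_C^\perp$ is bounded because $f$ has compact support. By Lemma~\ref{lem:affine} and \eqref{eq:exit}, the distance from $e$ to $J(\omega)$ is tight. By \eqref{eq:norm}, so is $e^R\|w\|$. Also $v^-(\omega')-v^-(\omega)\to0$ in probability, as both points are close to the direction of $g_{-\ell}^{-1}o$.

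\emph{New futures.} Keep the planes and pasts of $\omega$ and $\omega'$, and run fresh futures from $C$ and $C'$, maximally coupling the symbols at each step. The resulting trajectories $\tilde\omega$ and $\tilde\omega'$ each have law $\mathbf P$, independently of $R$. Put $t=t_{R-R_0}(\tilde\omega)$.

The functions $p_s$ are Lipschitz. So if the first $j$ new symbols agree, the next ones differ with conditional probability $O(\|w\|e^{d(o,\tilde g_jo)})$. The probability of a disagreement occurring while the sum of these bounds is at most $1/4$ is at most $1/4$. By \eqref{eq:sum} and the tightness of $e^R\|w\|$, we can thus fix $R_0$ so that, for large $r$, the first $t$ new symbols agree with probability at least $1/2$.

On this event, put $t'=t_R(\omega)$, $b=\tilde g_t$, $c=g_{t'}$, and
$$\omega_b=T^t\tilde\omega,\quad\omega_b'=T^t\tilde\omega',\quad\omega_c=T^{t'}\omega,\quad\omega_c'=T^{t'}\omega'.$$
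Exit times depend only on the symbols. Each of the four trajectories is therefore shifted by its own exit time, and \eqref{eq:exit} applies to it. Changing the future does not change $\bar\kappa$, so \eqref{eq:equiv} gives
\begin{equation}\label{eq:Y}
\bar\kappa_{\omega_b}\propto(a\,bc^{-1})_*\bar\kappa_{\omega_c},\qquad\bar\kappa_{\omega_b'}\propto(a'bc^{-1})_*\bar\kappa_{\omega_c'},
\end{equation}
where $a=\|bv^-(\omega)\|/\|cv^-(\omega)\|$ and $a'$ is the same ratio for $v^-(\omega')$.

The points $v^-(\omega)$, $v^+(\omega)$, and $v^+(\tilde\omega)$ are almost surely distinct. By \eqref{eq:norm}, $a$ and $\|bw\|$ are tight, while $a'/a\to1$ and $\|cw\|\to0$ in probability. The directions of $bw$, $v^-(\omega_b)$, and $v^-(\omega_b')$ are asymptotic in probability to that of $bo$. Finally, the distance from $\|bw\|\,be$ to $J(\omega_b)=bJ(\omega)$ is tight.

\emph{The limit.} Regard $\bar\kappa$ as a measure on $\R^{n,1}$, normalized against a fixed bump function at $0$. By Lusin's theorem there is a compact set $\Omega$ of trajectories, of measure as close to one as we wish, on which $v^-$, $J$, and $\bar\kappa$ are continuous. We may also assume that on $\Omega$ the support of $\bar\kappa$ contains $0$, and that $\kappa$ is determined up to a scalar by $\Pi^-$ and the past symbols.

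By \eqref{eq:exit}, we can choose a configuration for each large $r$ so that $\omega_b,\omega_b',\omega_c,\omega_c'\in\Omega$, the tight quantities stay in a compact subset of $(0,\infty)$, and the convergences above hold. Pass to a subsequence along which everything converges, and keep the same names for the limit trajectories. Then $\omega_c=\omega_c'$. Put $v=v^-(\omega_b)=v^-(\omega_b')$ and $e_\infty=\lim\|bw\|\,be$. We have $e_\infty\notin J(\omega_b)$, and
$$bu_w(e)b^{-1}\to u_v(e_\infty),\qquad cu_w(e)c^{-1}\to1.$$
The first similarity of normal spaces in \eqref{eq:Y} converges to some $\Theta$. Since $V_{C'}^\perp=u_w(e)V_C^\perp$, the second converges to $u_v(e_\infty)\Theta$. It follows that $\kappa_{\omega_b'}\propto u_v(e_\infty)_*\kappa_{\omega_b}$.

On the other hand, $\omega_b$ and $\omega_b'$ lie in $\Omega$ and have the same past symbols and the same pencil $\Pi^-$. So $\kappa_{\omega_b'}\propto\kappa_{\omega_b}$. Thus $e_\infty\in J(\omega_b)$, a contradiction.
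\end{proof}

\subsection{Intermediate subspaces}
Given $C$, the spaces $L^+$ and $L^-$ are independent. Their common value is therefore a function $L(C)$ of $C$ alone. Define $F=F(C)$ by $V_F=V_C\oplus L(C)$. This assignment is chain-invariant, and we may assume that $\dim F$ is constant.

By Proposition~\ref{prop:drift}, $\kappa_\omega$ is quasi-invariant under all translations of $\Pi^-\cap\cV_F$. Hence $\beta_\omega$ is absolutely continuous on that affine space. The planes in its support span $F$, so $F$ is $\cP^-$-measurable. It also follows that, under the law of $C$ given $F$, the plane $C$ is not confined to a proper subspace of $F$. By Lemma~\ref{lem:harmonic}, neither is $v^+$.

\begin{lemma}\label{lem:atomic}
The law $\pi$ of $F$ has an atom.
\end{lemma}

\begin{proof}
Write $W_k=(s_1,\dots,s_k)$ and let $\mathrm I$ denote mutual information. We first show that $\mathrm I(W_k;F)=o(k)$. Given the past symbols, $\Pi^-$ is determined by the orthogonal projection $\theta$ of $T_{v^-}\partial\HH^n$ onto $T_{v^-}\partial C$. The laws $\vartheta_k$ of $\theta$ given $(s_j)_{j\le k}$ form a martingale. The functional $\mathcal E(\vartheta)=\iint e^{-\|\theta-\theta'\|^2}d\vartheta\,d\vartheta$, with the Hilbert--Schmidt norm, is strictly convex. Since $g_k$ is conformal, $\mathcal E(\vartheta_k)=\mathcal E(\vartheta_0)\circ T^k$. Equality in Jensen's inequality gives $\vartheta_k=\vartheta_0$. So $\theta$ and $W_k$ are independent given the past symbols, and
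$$\mathrm I(W_k;F)\le\mathrm I(W_k;\cP^-)=\mathrm I(W_k;(s_j)_{j\le0})=o(k).$$
The last equality holds for every stationary process on a finite alphabet.

Next we show that
\begin{equation}\label{eq:dimzero}
t^{-1}\log\pi(B(F,e^{-t}))\to0\quad\text{in probability as }t\to\infty,
\end{equation}
using any Riemannian metric on the space of subspaces. Fix $\eps>0$ and sample $k_0$ trajectories independently given $F$. If $k_0$ is large, their endpoints $v^+$ span $F$ with probability at least $1-\eps$. Each word $W_k$ eventually determines its endpoint to within $e^{-\chi_0k/2}$. So some function $\hat F_k$ of the $k_0$ words is within $r_k=e^{-\chi_0k/3}$ of $F$ with probability at least $1-2\eps$ for large $k$. Conditional independence gives $\mathrm I(\hat F_k;F)\le k_0\,\mathrm I(W_k;F)=o(k)$.

Consider the event that $d(\hat F_k,F)<r_k$ and $\pi(B(F,2r_k))\le e^{-\eps k}$. Under the product of the marginal laws it has probability at most $e^{-\eps k}$. By the data processing inequality, its true probability is at most $(\mathrm I(\hat F_k;F)+\log2)/(\eps k)$, which tends to zero. This proves \eqref{eq:dimzero}.

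Now suppose that $\pi$ is non-atomic. Following \cite[\S5.2]{Miller}, we average over scales. Let $\zeta_{F,t}$ be the $\pi$-average of $z(F,F')$ over $F'\in B(F,e^{-t})$, and put $\bar\zeta_{F,t}=t^{-1}\int_0^t\zeta_{F,u}\,du$. For $s\in S$, let $\pi_s\le\pi$ be the image of $p_s\eta|_\cA$ under $F$, so that $s_*\pi_s=\pi_{s^{-1}}$. At $\pi_s$-almost every point, the differentiation theorem shows that the normalized restrictions of $\pi$ and $\pi_s$ to small balls are asymptotic in total variation. Since $s$ has bounded distortion, there is $b>0$ such that, $\pi_s$-almost everywhere,
$$\|\zeta_{sF,t}-s_*\zeta_{F,t}\|\le2\log\frac{\pi(B(sF,e^{-t+b}))}{\pi(B(sF,e^{-t-b}))}+o(1).$$
The integral in $t$ telescopes. By \eqref{eq:dimzero}, $\|\bar\zeta_{sF,t}-s_*\bar\zeta_{F,t}\|\to0$ in $L^1(\pi_s)$. A limit field therefore gives $\zeta_F\in\Prob(\PP(V_F))$ with $\zeta_{sF}=s_*\zeta_F$ for $\pi_s$-almost every $F$.

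Given $F$, any nonzero vector of $V_F$ has nonzero projection to $V_C$ with positive probability. Project $\zeta_{F(C)}$ to $\PP(V_C)$, discard the kernel, and normalize. This is a chain-invariant field on a set of positive measure, contradicting \eqref{eq:nofield}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Remove from $\eta$ the largest part that is absolutely continuous with respect to a countable sum of measures $\lambda_F$. The remainder is an irreducible current singular to every $\lambda_F$. If it is nonzero, apply this section to it, and let $F$ be an atom of $\pi$.

The restriction $\mu$ of the current to $\{C\in\cA\mid F(C)=F\}$ is an average of measures $\beta_\omega$. We have $T_C\cV_F=\operatorname{Hom}(V_C,L(C))$. By Theorem~\ref{thm:dpr}, $V(\mu,C)$ contains the maps $\langle\cdot,v\rangle e$ for all $e\in L(C)$ and $\mu_C$-almost every $v$. These span $T_C\cV_F$ by Lemma~\ref{lem:harmonic}. Thus $\mu\ll\lambda_F$, a contradiction.
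\end{proof}

\section{Identification of the measure class}\label{sec:BR}

From now on $\Gamma$ is geometrically finite and Zariski dense. Put $q=n-m$. Let $\hat\nu$ be a finite measure representing the image of the BR class under $g\mapsto gC_*$. It is obtained by choosing $\xi$ according to $\nu$ and then a smoothly distributed plane in $\cC_\xi=\{C\mid\xi\in\partial C\}$.

\begin{prop}\label{prop:BR}
If $\eta\ll\lambda$ is a nonzero irreducible current, then $\delta>q$ and $\eta$ is equivalent to $\hat\nu$. In particular, $\eta$ is ergodic.
\end{prop}

\begin{proof}
Let $\cB$ be a set of positive $\lambda$-measure on which the measures $\sigma_C$ of Lemma~\ref{lem:harmonic} exist with uniform $c$ and $\alpha$. We claim that $\delta>q$ and $\hat\nu(\cB)>0$.

Work in the Klein model. Choose affine coordinates $(x,y)\in\R^m\times\R^q$ so that $\{y=0\}$ is a density point of $\cB$. Nearby planes are graphs $y=Px+b$. For small $r$, the map $\Phi(x,y)=(x,y/r)$ does not decrease distances, and it dilates $(P,b)$ by $1/r$. Let $\sigma$ be the Lebesgue average of $\sigma_C$ over the planes of $\cB$ with $\|P\|,|b|\le r$. The proportion of these planes whose $\Phi$-image meets a given ball of radius $\varrho$ is $O(\varrho^q)$. Therefore, uniformly in $r$,
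\begin{equation}\label{eq:frost}
\Phi_*\sigma(B(p,\varrho))=O(\varrho^{q+\alpha}).
\end{equation}
In particular $\delta\ge q+\alpha$, and $\sigma$ is carried by the conical limit points.

We now approximate $\sigma$ by measures absolutely continuous with respect to $\nu$. Fix $q'\in(q,\delta)$ and two probabilities $\nu_1,\nu_2\ll\nu$ with disjoint compact supports, giving mass $O(\varrho^{q'})$ to balls of radius $\varrho$. The ray to a conical point $\xi$ passes uniformly close to arbitrarily distant orbit points $\gamma o$. One of the two supports is far from $\gamma^{-1}o$, and on it $\gamma$ is a contraction of bounded distortion. Thus, given $t>0$, we can measurably choose $t_\xi\le t$ and a probability $\nu_\xi=\gamma_*\nu_i$ on $B(\xi,t_\xi)$ whose $q$-potential is everywhere $O(t_\xi^{-q})$. Put $\sigma'=\int\nu_\xi\,d\sigma(\xi)\ll\nu$.

To bound $I_q(\Phi_*\sigma')$, consider pairs with $t_\xi\ge t_{\xi'}$. Those with $|\Phi\xi-\Phi\xi'|\ge4t_\xi/r$ contribute at most $2^qI_q(\Phi_*\sigma)$. By \eqref{eq:frost}, this is bounded, and the other pairs contribute
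$$O\Bigl(\int t_\xi^{-q}(t_\xi/r)^{q+\alpha}\,d\sigma(\xi)\Bigr)=O(t^\alpha r^{-q-\alpha}).$$
Taking $t$ small in terms of $r$ makes the energy bounded independently of $r$.

Choose $(x,y)$ according to $\Phi_*\sigma'$, choose $P$ uniformly in the unit ball, and put $b=y-Px$. By the projection theorem, the law of $(P,b)$ has a density bounded in $L^2$ and supported in a bounded set, uniformly in $r$. The complement of $\Phi\cB$ in that set has measure tending to zero with $r$. So for small $r$ this law charges $\Phi\cB$. Its image under $\Phi^{-1}$ is absolutely continuous with respect to $\hat\nu$, which proves the claim.

Since $\delta>q$, the projection theorem gives $\hat\nu\ll\lambda$. The invariant set $\{d\hat\nu/d\lambda=0\}$ is $\eta$-null, as otherwise we could choose $\cB$ inside it. So $\eta\ll\hat\nu$. By Theorem~\ref{thm:erg}, $\hat\nu$ is $\Gamma$-ergodic, and the two measures are equivalent.
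\end{proof}

\section{Superrigidity and the Margulis criterion}\label{sec:super}

\begin{thm}\label{thm:arith}
Let $\eta$ be a limiting current of closed orbits $\Gamma C_i$, where the limit set of $\Gamma_{C_i}$ spans $C_i$. Suppose that the restriction of $\eta$ to some invariant set is nonzero, irreducible, and absolutely continuous with respect to $\lambda$. Then $\Gamma$ is contained in an arithmetic lattice.
\end{thm}

\subsection{The equivariant map}
Let $K$ be the finitely generated field of matrix entries of $\Gamma$. Let $\sigma:K\to k$ be an embedding, where $k$ is $\mathbb C$ or a $p$-adic field. Applying $\sigma$ to the entries gives a Zariski dense representation $\rho:\Gamma\to H=\SO(n,1;k)$. Enlarge $k$ by adjoining its finitely many extensions of degree at most $n+1$.

Each $V_{C_i}$ is spanned by attracting eigenvectors of elements of $\Gamma_{C_i}$, and each of these is defined over an extension of $K$ of degree at most $n+1$. Extending $\sigma$, we see that $\rho(\Gamma_{C_i})$ fixes a point of the Grassmannian $X$ of $(m+1)$-dimensional subspaces of $k^{n+1}$. As in \cite{BFMS}, this point lifts $\eta_i$ to an invariant measure on $\cO\times X$. Passing to the limit gives a $\rho$-equivariant map
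$$\psi:\cC\to\Prob(X),$$
defined $\hat\nu$-almost everywhere by Proposition~\ref{prop:BR}. By ergodicity and Theorem~\ref{thm:bdl}, it takes values in one orbit $H/L$. We write $\psi(g)=\psi(gC_*)$, which is right $AU$-invariant.

For $g\in G$, let $\nu_g$ be the pullback of $\nu$ under $N\ni\sn\mapsto(g\sn)^-$. Since $\delta>q$, the projection theorem shows that
\begin{equation}\label{eq:proj}
\text{the image of $\nu_g$ in $N/\sm U\sm^{-1}$ is absolutely continuous for almost every $\sm\in M$.}
\end{equation}
Thus a null subset of $\cC_\xi$ is also null in $\cC_\xi\cap\cC_{\xi'}$ for $\nu$-almost every $\xi'$. In particular, $\psi$ is defined BMS-almost everywhere.

\subsection{Planes through a limit point}

\begin{lemma}\label{lem:slice}
Let $\psi:\cC\to H/L$ be any $\hat\nu$-measurable $\rho$-equivariant map.
\begin{enumerate}
\item If $k$ is $p$-adic and $L$ is algebraic or open, then $\psi$ is essentially constant.
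\item If $k=\mathbb C$ and $L$ is real algebraic, then for $\nu$-almost every $\xi$ the restriction of $\psi$ to $\cC_\xi$ agrees almost everywhere with a semialgebraic map $\psi_\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $L$ is algebraic, treating $H$ as a real group in case (2). We begin with the standard algebraic hull argument \cite{Zim,BF}. Let $(T,Q)$ be $(U,AN)$ with the BR class, or $(A,M)$ with the BMS class. Choose a minimal algebraic subgroup $L_0$ admitting a $\rho$-equivariant, right $T$-invariant map $\phi:G\to H/L_0$. For any other such map $\phi'$ to an algebraic homogeneous space, $(\phi,\phi')$ takes values in a single $H$-orbit by ergodicity. Minimality then shows that $\phi'$ is the composition of $\phi$ with a unique $H$-map.

Apply this to $\psi$ and to the right translates of $\phi$ by $Q$. We obtain a point $z_0\in H/L$ fixed by $L_0$ and a measurable, hence continuous, homomorphism $\tau:Q\to N_H(L_0)/L_0$ such that
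\begin{equation}\label{eq:hull}
\psi(gx)=\phi(g)\tau(x)z_0
\end{equation}
for each $x\in Q$ and almost every $g$.

(1) If $L$ is algebraic, $\tau$ is trivial since $Q$ is connected. So $\psi$ is $N$-invariant for the BR class and $M$-invariant for the BMS class. The same holds if $L$ is open. Indeed, $H/L$ is then countable, so for $x$ near $1$ in $N$ or $M$ the $T$-invariant set $\{g\mid\psi(gx)=\psi(g)\}$ has positive measure, and is therefore conull.

For typical $g$, the value $\psi(g\sn\sm)$ is thus almost everywhere a function of $\sm$. By \eqref{eq:proj}, the same formula holds for $\nu_g$-almost every $\sn$. By $M$-invariance the function is constant. So $\psi$ has an essential value on $\cC_\xi$. By \eqref{eq:proj} again, the values at $\xi$ and $\xi'$ agree for almost every pair.

(2) For $Q=M$, the homomorphism $\tau$ is algebraic because $M$ is compact. For $Q=AN$, its restriction to $N=[AN,AN]$ is unipotent by Lie's theorem, and so is polynomial. Let $\Psi(\sn)=\tau(\sn)z_0$ be the resulting regular map on $N$. Fix a typical $g$. By \eqref{eq:hull}, for almost every $\sm$ there is $h_\sm\in H$ with
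$$\psi(g\sn\sm)=h_\sm\Psi(\sm^{-1}\sn\sm)$$
for almost every $\sn$. Both sides are invariant under $\sm U\sm^{-1}$, so by \eqref{eq:proj} this also holds for $\nu_g$-almost every $\sn$. For such $\sn$, \eqref{eq:hull} with $Q=M$ shows that the left side agrees almost everywhere with a semialgebraic function $f_\sn(\sm)$.

Since $\Lambda$ is Zariski dense in the sphere, we can choose a Zariski dense sequence $\sn_j$ of these points. By the Noetherian property there is $j_0$ such that, for every $\sm$, an element of $H$ fixing $\Psi(\sm^{-1}\sn_j\sm)$ for all $j\le j_0$ fixes $\Psi(N)$ pointwise. The equations $h\Psi(\sm^{-1}\sn_j\sm)=f_{\sn_j}(\sm)$, $j\le j_0$, are solvable for almost every $\sm$, so they have a solution $h'_\sm$ that is semialgebraic in $\sm$. Then $\psi(g\sn\sm)=h'_\sm\Psi(\sm^{-1}\sn\sm)$ almost everywhere. Define $\psi_{g^+}$ to be the generic value of the right side on the fibers of $N\times M\to\cC_{g^+}$.
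\end{proof}

\subsection{The proof of Theorem~\ref{thm:arith}}
We will use that a connected normal subgroup of $\SO_{n+1}$ of positive dimension fixes no point of $X$. For $n\ne3$ it is the whole group. For $n=3$ its invariant subspaces have even dimension, whereas $m+1=3$.

Suppose that $k$ is $p$-adic. If $L$ were contained in a proper algebraic subgroup, Lemma~\ref{lem:slice}(1) would contradict the Zariski density of $\rho$. So $L$ is Zariski dense. The pointwise stabilizer of the support in Theorem~\ref{thm:bdl} is then normal in $H$, hence finite, and $L$ is compact. Applying Lemma~\ref{lem:slice}(1) to a compact open subgroup containing $L$ shows that $\rho$ is bounded.

Suppose that $k=\mathbb C$. By \eqref{eq:proj}, for almost every pair $(\xi,\xi')$ we have $\psi_\xi=\psi=\psi_{\xi'}$ almost everywhere on $\cC_\xi\cap\cC_{\xi'}$. Since $\nu$ is quasi-invariant, we can fix a pair for which the set
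$$\mathcal Z=\{(g,h)\in G\times H\mid g\xi\ne\xi',\ h\psi_\xi(g^{-1}C)=\psi_{\xi'}(C)\text{ for almost every }C\in\cC_{g\xi}\cap\cC_{\xi'}\}$$
contains the graph of $\rho$. A semialgebraic set is null exactly when it has empty interior, so $\mathcal Z$ is semialgebraic. It therefore contains a nonempty open subset of the real Zariski closure $\mathcal G$ of the graph.

Let $H_1$ be the identity component of $\{h\mid(1,h)\in\mathcal G\}$. For some $(g,h)$ we have $(g,h_1h)\in\mathcal Z$ for all $h_1\in H_1$ near $1$. Using a countable dense set of such $h_1$, we find that $H_1$ fixes one of the measures $\psi_{\xi'}(C)$.

The group $H_1$ is normalized by $\rho(\Gamma)$, so the complex Zariski closures of its characteristic subgroups are normal in $H$. In particular its radical is trivial. The product of its noncompact factors fixes the support of the measure pointwise by Theorem~\ref{thm:bdl}, and so is trivial too. Thus $H_1$ is compact and semisimple. The ideal complementary to $\mathfrak h_1$ in the Lie algebra of $\mathcal G$ is the graph of a homomorphism $\iota:\mathfrak g\to\mathfrak h$ with $\iota\Ad\gamma=\Ad\rho(\gamma)\,\iota$.

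If $\iota=0$, then $\rho$ is bounded. If its complexification is an isomorphism, then $\tr\Ad\rho(\gamma)=\tr\Ad\gamma$ for all $\gamma$. In the remaining case $n=3$, $\iota$ is an isomorphism onto one factor $\mathfrak{sl}_2(\mathbb C)$, and $\rho$ is bounded in the other. Then $\rho(\gamma)$ has no eigenvalue of modulus one when $\gamma$ is loxodromic. This is impossible, since a loxodromic element of $\Gamma_{C_1}$ has the eigenvalue $1$ or $-1$.

We have shown that $\rho$ is bounded unless $k=\mathbb C$ and $\sigma$ is the identity on the adjoint trace field $K_0\subseteq K$. A transcendental trace could be sent to an arbitrarily large complex number, while adjoint traces in a compact group are at most $\dim G$ in modulus. So $K_0$ is a number field. Each of its places is induced by some $\sigma$ as above. Therefore $\Gamma$ is bounded at every place of $K_0$ other than the given one. Margulis' criterion, as stated in \cite[Thm~7.1]{Miller}, says precisely that such a group lies in an arithmetic lattice. \qed

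\section{The proofs of Theorems~\ref{thm:acyl}, \ref{thm:fuchsian}, and \ref{thm:volume}}\label{sec:proofs}

\begin{cor}\label{cor:branch}
Let $\cO$ be branching. Then $\lambda|_\cO$ is ergodic. Given infinitely many distinct closed orbits $\Gamma C_i$ in $\cO$, one of the following holds.
\begin{enumerate}
\item Their normalized counting measures converge to $\lambda|_\cO$, and $\Gamma$ lies in an arithmetic lattice.
\item There is a subspace $F$ with $m<\dim F<n$, containing members of infinitely many $\Gamma C_i$, such that some current on $\cO$ is not singular to $\lambda_F$.
\end{enumerate}
\end{cor}

\begin{proof}
Ergodicity follows from Propositions~\ref{prop:branch} and \ref{prop:BR}. The returns of $C_i$ form finitely many $\Gamma_{C_i}$-orbits, so the limit set of $\Gamma_{C_i}$ is $\Lambda_{C_i}$ and spans $C_i$.

Fix $\varphi\in C_c(\cO)$ with $\varphi\ge1_\cK$, and normalize so that $\eta_i(\varphi)=\lambda(\varphi)$. Compact subsets of $\cO$ are covered by finitely many translates of $\cK$, so the $\eta_i$ are precompact. If all their limits are absolutely continuous, then ergodicity and Theorem~\ref{thm:arith} give (1). Otherwise Theorem~\ref{thm:measure} and Lemma~\ref{lem:noncon} give (2).
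\end{proof}

\subsection{Acylindrical manifolds}
For hypersurfaces, alternative (2) cannot occur. The following criterion thus gives an arithmeticity theorem in every dimension.

\begin{prop}\label{prop:acyl}
Let $m=n-1$. Suppose that, for every geodesic subspace $B$ of codimension two, any two nonempty open subsets of $\Lambda$ are joined by a continuum of conical limit points disjoint from $\partial B$. Then $\cC^*$ is branching.
\end{prop}

\begin{proof}
We use a separation argument in the spirit of \cite[\S2]{MMO}. Take $o$ in the interior of $D$, and draw a Cayley graph of $\Gamma$ on $\Gamma o$ with geodesic edges. Let $\cK$ be the set of hyperplanes meeting a small open neighborhood of the edges at $o$. A hyperplane lies in $\cC^*$ exactly when it has limit points strictly on both sides. It then meets the graph, so $\Gamma\cK=\cC^*$.

Two orbit points can be joined in the graph within bounded distance of the union of the geodesic between them and the cusp horoballs that it enters. Only finitely many of these horoballs exceed a given Euclidean size. Hence orbit points close to a conical point $\xi$ are joined by paths close to $\xi$. If $\xi\notin\Lambda_C$, no edge near $\xi$ meets $C$, so all orbit points near $\xi$ lie on one side of $C$. This side is locally constant in $\xi$. Consequently, every continuum of conical points that meets both sides of $\partial C$ meets $\Lambda_C$.

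If $\cC^*$ is not branching, there are $C_j\to C$ in $\overline\cK$ such that $\Lambda_{C_j}$ converges to a subset of $\partial B$, for some $B$ of codimension two. Choose a continuum of conical points that avoids $\partial B$ and meets both sides of $\partial C$. For large $j$ it meets both sides of $\partial C_j$ and avoids $\Lambda_{C_j}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyl}]
We show that any two nonempty open subsets of $\Lambda$ are joined by a continuum in $\Lambda$ avoiding a given countable set. This is clear if $\Lambda=S^2$.

Otherwise, by Thurston's uniformization theorem \cite{Mor}, $\Gamma$ is isomorphic to a geometrically finite group whose core has compact totally geodesic boundary. Its limit set $\Lambda_0$ is a Sierpi\'nski carpet, complementary to round disks with disjoint closures. By Floyd \cite{Floyd}, the Floyd boundary of a geometrically finite Kleinian group maps continuously onto the limit set, two-to-one over rank one parabolic points and injectively elsewhere. Applied to both groups, this gives a continuous surjection $\Lambda_0\to\Lambda$ with finite fibers.

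By Moore's theorem, collapsing the closed disks yields a $2$-sphere. In a sphere the complement of a countable set is path connected, and paths that miss the collapsed disks lift to $\Lambda_0$. Every nonempty open subset of $\Lambda_0$ has uncountably many points off the closed disks. This gives the required continuum.

Proposition~\ref{prop:acyl} and Corollary~\ref{cor:branch} now prove the first assertion. By Proposition~\ref{prop:branch} and Theorem~\ref{thm:measure}, an ergodic current on $\cC^*$ is atomic or absolutely continuous. It is then carried by one closed orbit, or is a multiple of the ergodic measure $\lambda$.
\end{proof}

\subsection{Fuchsian ends}
Assume the hypotheses of Theorem~\ref{thm:fuchsian}. The complement of $D$ is a locally finite union of open half-spaces $\cH_Z$ with disjoint closures, where $Z$ runs over the boundary hyperplanes of $D$. The double of the core has finite volume, so each $\Gamma_Z$ is a lattice in the stabilizer $G_Z$ of $\cH_Z$.

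Fix an invariant family of open cusp horoballs with disjoint closures. Let $\cH_Z^\eps$ be the open $\eps$-neighborhood of $\cH_Z$, with $\eps$ so small that the closures of these neighborhoods meet only inside the horoballs. If $\partial\core(Y)$ is compact, choose the horoballs disjoint from the neighborhoods. Let $D_0$ be the complement of all the horoballs and neighborhoods. It lies in the interior of $D$ and has compact quotient.

\begin{lemma}\label{lem:fuchsian}
Every plane in $\cC^*$ meets $D_0$, and $\cC^*$ is branching.
\end{lemma}

\begin{proof}
Let $C\in\cC^*$. The set $C\cap D$ is the complement in $C$ of half-spaces with disjoint closures, so it equals $\Hull(\partial C\cap\Lambda)$. We claim that $C\cap D_0$ accumulates at each $\xi\in\partial C\cap\Lambda$.

Otherwise some half-space neighborhood $\cH\subset C$ of $\xi$ misses $D_0$. If $m\ge3$, every horosphere meets $\cH$ in a connected set. The part of $\cH$ outside the horoballs is then connected, and lies in one $\cH_Z^\eps$. If the boundary is compact, $\cH$ is covered by disjoint open sets, and again lies in one $\cH_Z^\eps$. In both cases a neighborhood of $\xi$ in $\partial C$ lies in the closed ball at infinity of $\cH_Z$. Since $\xi$ is not in the open ball, the round sphere $\partial C$ lies entirely in the closed ball. This contradicts $C\in\cC^*$.

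Choose an open set $Q$ with compact closure in the interior of $D$ and $\Gamma Q\supseteq D_0$. Let $\cK$ consist of the planes meeting $Q$. Then $\Gamma\cK=\cC^*$ and $\Lambda_C=\partial C\cap\Lambda$. For $C\in\overline\cK$, the set $\Hull(\Lambda_C)=C\cap D$ contains an $m$-ball of definite radius centered in $\overline Q$. This gives the uniform spanning condition.
\end{proof}

\begin{lemma}\label{lem:proper}
Suppose that $m<\dim F<n$ and that a current $\eta$ on $\cC^*$ is not singular to $\lambda_F$. Then the image of $F$ lies in a properly immersed totally geodesic submanifold other than $Y$.
\end{lemma}

\begin{proof}
By Lee and Oh \cite{LO}, the totally geodesic submanifolds of dimension at least two contained in $\core(Y)$ all lie in finitely many properly immersed ones, which are also contained in the core. We may therefore assume that $F\not\subseteq D$, and then $\lambda_F$-almost every plane in $\cC^*$ crosses some $Z$. There are $c>0$ and a $\Gamma_F$-invariant set $\cB\subseteq\cV_F\cap\cC^*$ of positive $\lambda_F$-measure with
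\begin{equation}\label{eq:dom}
c\textstyle\sum_{\gamma\in\Gamma/\Gamma_F}\gamma_*(\lambda_F|_\cB)\le\eta.
\end{equation}
We first show that $\cB$ is conull in $\cV_F\cap\cC^*$, adapting \cite[\S4.4]{Miller}.

Let $\cU_Z\subset\cV_F$ be the set of planes crossing $Z$, and suppose that $\cB\cap\cU_Z$ is not null. Let $H_Z$ be the connected isometry group of $F\cap Z$. Its orbits in $\cU_Z$ are the level sets of the angle $\theta$ with $Z$. Choose representatives $C_\theta$ with a common intersection with $Z$, so that all are preserved by one subgroup $\SO_0(m-1,1)$. Let $G'$ be the stabilizer of $F$ in $G_Z$, and put $\Gamma'=\Gamma\cap G'$. For a suitable compact interval of angles, $u(h)=\int1_\cB(hC_\theta)\,d\theta$ is a nonzero bounded $\SO_0(m-1,1)$-invariant function on $\Gamma'\backslash G'$. By \eqref{eq:dom}, the image of $u\,dh$ in $\Gamma_Z\backslash G_Z$ is locally finite.

If the boundary is compact, this measure is finite. If $m\ge3$, it is invariant under a unipotent flow. By Dani \cite{Dani}, ergodic locally finite measures for a unipotent flow on a lattice quotient are finite, so some flow-invariant set has finite positive measure. In either case $L^2(\Gamma'\backslash G')$ has a nonzero vector fixed by a noncompact closed subgroup of $H_Z$. By the Howe--Moore theorem it is fixed by $H_Z$. As $G'/H_Z$ is compact, $\Gamma'$ is a lattice in $G'$. Moore's ergodicity theorem now shows that $1_\cB$ depends only on $\theta$ on $\cU_Z$.

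The subspace $F$ crosses a second boundary hyperplane. Otherwise $z(C,Z)$ would be a $\Gamma_F$-equivariant field on $\cV_F$, and transporting it would contradict Proposition~\ref{prop:branch} for the current on the left of \eqref{eq:dom}. Let $Z'\ne Z$ be any boundary hyperplane crossed by $F$. On $\cU_Z\cap\cU_{Z'}$, the distribution $1_\cB$ is annihilated by the Lie algebras of $H_Z$ and $H_{Z'}$. These are distinct maximal subalgebras of $\mathfrak{so}(V_F)$, so $1_\cB$ is locally constant there.

The planes in any $H_Z$-orbit in $\cU_Z$ cover $F$, so the orbit meets $\cU_{Z'}$. Hence $1_\cB$ is a locally constant function of $\theta$, and $\cB$ is conull in $\cU_Z$. It is then not null in $\cU_{Z'}$, and so is conull there too. Thus $\cB$ is conull in $\cV_F\cap\cC^*$. By \eqref{eq:dom}, the translates of $F$ are locally finite in the interior of $D$.

It remains to prove local finiteness in $\HH^n$. Suppose that distinct translates $F_j$ converge to $F_\infty$. Then $F_\infty\subseteq\overline\cH_Z$ for some $Z$. Let $Z_0\subset D_0$ be the part of the boundary of $\cH_Z^\eps$ outside the horoballs; $\Gamma_Z$ acts cocompactly on it. The part of $F_j$ outside the horoballs is connected, meets $D_0$, and for large $j$ meets $\cH_Z^\eps$. It therefore meets $Z_0$. By local finiteness there, we may assume that $F_j=\gamma_jF_1$ with $\gamma_j\in\Gamma_Z$.

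Write $\cH_Z=\{x\mid\langle x,n_Z\rangle>0\}$, and let $w$ and $w_\infty=\lim\gamma_jw$ be the projections of $n_Z$ to $V_{F_1}$ and $V_{F_\infty}$. Since $F_\infty\subseteq\overline\cH_Z$ and $F_1\not\subseteq\overline\cH_Z$, the vector $w_\infty$ lies in the closed past cone and $w$ does not. As $\langle w,w\rangle=\langle w_\infty,w_\infty\rangle$, it follows that $w$ is a future null vector and $\gamma_jw\to0$. In particular, $[w]$ is not a parabolic point.

Now $F_1$ meets the boundary of $\cH_Z^\eps$ in a horosphere centered at $[w]$. An end of this horosphere cannot lie in a cusp horoball, so $F_1\cap Z_0$ is unbounded. Cocompactness and local finiteness on $Z_0$ make $\Gamma_Z\cap\Gamma_{F_1}$ infinite. This group fixes $w$, so $[w]$ is parabolic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fuchsian}]
A maximal submanifold that meets the core but not $Y^*$ is one of the finitely many boundary components. The others give infinitely many closed orbits in $\cC^*$, which is branching by Lemma~\ref{lem:fuchsian}. Maximality and Lemma~\ref{lem:proper} exclude alternative (2) of Corollary~\ref{cor:branch}.
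\end{proof}

\subsection{Arbitrary ends}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $\cO$ be the set of planes whose image meets $Y_1$. Let $\eta_i$ be the counting measure on the lifts of $\Sigma_i$, divided by $\vol(\Sigma_i\cap Y_1)$. Each lift in a given compact subset of $\cO$ accounts for a definite amount of this volume, with bounded overlap. So a subsequence converges to a current $\eta$.

Put $K_C=\partial C\cap\Lambda$, and choose a compact $Q\subset D$ with $\Gamma Q=D$. The function $C\mapsto\vol_m(Q\cap\Hull(K_C))$ is upper semicontinuous with compact support in $\cO$. Its $\eta_i$-integrals are bounded below by hypothesis, so its $\eta$-integral is positive. Hence the restriction $\eta_0$ of $\eta$ to the planes spanned by $K_C$ is nonzero. If $\eta_0$ is irreducible, then Theorem~\ref{thm:measure} and Lemma~\ref{lem:noncon} give $\eta_0\ll\lambda$, and Theorem~\ref{thm:arith} applies.

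Suppose instead that a nonzero invariant part of $\eta_0$ carries an equivariant field. Let $\cK$ consist of the planes meeting $Q$. Every point of $C\cap D$ is within a fixed distance $R_1$ of a return, so $\Lambda_C=K_C$, and Lemma~\ref{lem:end} provides $\xi_C$. If $K_C$ accumulates at a point other than $\xi_C$, then $N_{R,t}(C)/t\to\infty$ for some $R$. By Fatou's lemma this happens only on a null set.

Place $\xi_C$ at infinity in the upper half-space model of $C$. Then $K_C\smallsetminus\{\infty\}$ is discrete and has at least two points. Above each of its points $\xi$, let $p_\xi$ have height equal to the distance from $\xi$ to its nearest neighbor. A hyperbolic ball of radius $R_1+1$ meets boundedly many of the rays $[p_\xi,\xi)$.

Let $\mathcal R(C,x,y)$ say that some $\xi$ satisfies $d(x,p_\xi)\le R$ and $d(y,[p_\xi,\xi))\le R_1+1$. The right integrand in \eqref{eq:mtp} is bounded. For large $R$, the left integrand is infinite on a set of positive measure. This contradiction shows that $\eta_0$ is irreducible.
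\end{proof}

\section{A counterexample for surfaces}\label{sec:example}

Zhang \cite[Thm~1.11]{Zhang} found closed nonelementary planes in the Apollonian orbifold which degenerate to elementary ones. That orbifold covers an arithmetic orbifold. We produce a degeneration of the same kind from reflections alone, so that it is available in nonarithmetic packings.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Consider the packing of $S^2$ by seven disks: a central disk, a ring of five congruent disks around it, and the exterior of the circle enclosing the ring. It has ten triangular interstices. Each has a dual circle through its three vertices, orthogonal to the three adjacent circles, and the dual circles bound disjoint open disks. Let $\Gamma^*$ be generated by the reflections in them, and let $\Gamma$ be its orientation-preserving subgroup.

By Poincar\'e's theorem, $\Gamma$ is torsion-free and geometrically finite. The fundamental domain of $\Gamma^*$ at infinity consists of one ideal polygon in each of the seven disks, and the reflections in its sides tile that disk. The components of the domain of discontinuity are thus round, so $Y=\Gamma\backslash\HH^3$ has Fuchsian ends.

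The five inner dual circles form a ring of congruent tangent circles. Two nonadjacent ones bound planes at distance $d$, where $\cosh d=8\cos^2(\pi/5)-1=2+\sqrt5$. The product of their reflections is an element $\gamma\in\Gamma<\mathrm{PSL}_2(\mathbb C)$ with
$$\tr^2\gamma=4\cosh^2d=36+16\sqrt5.$$
Since $\Gamma$ has parabolic elements, an arithmetic lattice containing it would be noncocompact. All its squared traces would then lie in an imaginary quadratic field \cite[Ch~8]{MR}. So $Y$ covers no arithmetic orbifold.

Take three mutually tangent open disks $B_1,B_2,B_3$ of the packing, and let $p_i$ be the point of tangency of the two other than $B_i$. The two dual circles through $p_i$ generate an infinite dihedral group. Among its mirrors is a sequence $M_i^k$ shrinking to $p_i$, each orthogonal to $\partial B_j$ for $j\ne i$. For large $k$, the mirrors $M_1^k,M_2^k,M_3^k$ bound disjoint small closed disks. They have a common orthogonal circle $\partial C_k$, which converges to the dual circle through $p_1,p_2,p_3$. The reflections in the three mirrors preserve $C_k$. Their even words form a group $\Delta_k<\Gamma$, and $\Delta_k\backslash C_k$ is a convex cocompact pair of pants.

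The circles $\partial C_k$ and $\partial B_3$ are both orthogonal to $M_1^k$ and $M_2^k$. They therefore meet exactly at the fixed points of the product of these two reflections, which lie inside the small disks. Hence the closed arc of $\partial C_k$ between $M_1^k$ and $M_2^k$ misses $\partial B_3$, and for large $k$ it lies in $B_3$. The other two arcs lie in $B_1$ and $B_2$ for the same reason.

Thus a fundamental domain for $\Delta_k$ in $C_k$ has closure disjoint from $\Lambda$, and $\Delta_k\backslash C_k\to Y$ is proper. In particular $\Delta_k$ has finite index in $\Gamma_{C_k}$, and the index is one because the Euler characteristic is $-1$. The plane $C_k$ crosses the boundary of $D$ transversely, so the surface meets $Y^*$. Its cuff lengths tend to infinity with $k$, so infinitely many of these surfaces are distinct.
\end{proof}

We do not know whether a $3$-manifold with Fuchsian ends and cusped boundary must cover an arithmetic orbifold if its closed planes are dense in $\cC^*$.

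\begin{thebibliography}{99}
\small
\bibitem{Adams} S. Adams. Trees and amenable equivalence relations. \emph{Ergodic Theory Dynam. Systems} 10 (1990).
\bibitem{AM} G. Alberti and A. Marchese. On the differentiability of Lipschitz functions with respect to measures in the Euclidean space. \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem{BDL} U. Bader, B. Duchesne, and J. L\'ecureux. Almost algebraic actions of algebraic groups and applications to algebraic representations. \emph{Groups Geom. Dyn.} 11 (2017).
\bibitem{BFMS} U. Bader, D. Fisher, N. Miller, and M. Stover. Arithmeticity, superrigidity, and totally geodesic submanifolds. \emph{Ann. of Math.} 193 (2021).
\bibitem{BF} U. Bader and A. Furman. An extension of Margulis's superrigidity theorem. In \emph{Dynamics, Geometry, Number Theory}, Univ. of Chicago Press, 2022.
\bibitem{BO} Y. Benoist and H. Oh. Geodesic planes in geometrically finite acylindrical $3$-manifolds. \emph{Ergodic Theory Dynam. Systems} 42 (2022).
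\bibitem{BQ} Y. Benoist and J.-F. Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. \emph{Ann. of Math.} 174 (2011).
\bibitem{Dani} S. G. Dani. On orbits of unipotent flows on homogeneous spaces. \emph{Ergodic Theory Dynam. Systems} 4 (1984).
\bibitem{DPR} G. De Philippis and F. Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.} 184 (2016).
\bibitem{EL} A. Eskin and E. Lindenstrauss. Random walks on locally homogeneous spaces. Preprint.
\bibitem{EM} A. Eskin and M. Mirzakhani. Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space. \emph{Publ. Math. IH\'ES} 127 (2018).
\bibitem{Floyd} W. Floyd. Group completions and limit sets of Kleinian groups. \emph{Invent. Math.} 57 (1980).
\bibitem{KM} A. Karlsson and G. Margulis. A multiplicative ergodic theorem and nonpositively curved spaces. \emph{Comm. Math. Phys.} 208 (1999).
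\bibitem{KO} D. M. Kim and H. Oh. Rigidity of Kleinian groups via self-joinings. \emph{Invent. Math.} 234 (2023).
\bibitem{Led} F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.
\bibitem{LO} M. Lee and H. Oh. Properness and finiteness of totally geodesic submanifolds in the convex core. \emph{Geom. Topol.}, to appear. arXiv:2511.09377.
\bibitem{MR} C. Maclachlan and A. Reid. \emph{The Arithmetic of Hyperbolic $3$-Manifolds}. Springer, 2003.
\bibitem{MM} G. Margulis and A. Mohammadi. Arithmeticity of hyperbolic $3$-manifolds containing infinitely many totally geodesic surfaces. \emph{Ergodic Theory Dynam. Systems} 42 (2022).
\bibitem{MT} G. Margulis and G. Tomanov. Invariant measures for actions of unipotent groups over local fields on homogeneous spaces. \emph{Invent. Math.} 116 (1994).
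\bibitem{Mat} P. Mattila. \emph{Geometry of Sets and Measures in Euclidean Spaces}. Cambridge Univ. Press, 1995.
\bibitem{MS} F. Maucourant and B. Schapira. On topological and measurable dynamics of unipotent frame flows for hyperbolic manifolds. \emph{Duke Math. J.} 168 (2019).
\bibitem{MMO} C. McMullen, A. Mohammadi, and H. Oh. Geodesic planes in the convex core of an acylindrical $3$-manifold. \emph{Duke Math. J.} 171 (2022).
\bibitem{Miller} N. Miller. Arithmeticity, superrigidity, and totally geodesic submanifolds of infinite-volume hyperbolic manifolds. arXiv:2610.23594.
\bibitem{Mor} J. Morgan. On Thurston's uniformization theorem for three-dimensional manifolds. In \emph{The Smith Conjecture}, Academic Press, 1984.
\bibitem{Sul} D. Sullivan. Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups. \emph{Acta Math.} 153 (1984).
\bibitem{Win} D. Winter. Mixing of frame flow for rank one locally symmetric spaces and measure classification. \emph{Israel J. Math.} 210 (2015).
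\bibitem{Zhang} Y. Zhang. Elementary planes in the Apollonian orbifold. \emph{Trans. Amer. Math. Soc.} 376 (2023).
\bibitem{Zim} R. Zimmer. \emph{Ergodic Theory and Semisimple Groups}. Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
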